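\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\reg}{reg}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{On signatures and cohomological dimension\\ of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a Coxeter group has a Gram matrix with $q$ negative eigenvalues, then its
virtual cohomological dimension exceeds the largest rank of its free abelian
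subgroups by at most $q(44\log^*q+C)$. Here $\log^*$ is the iterated logarithm
and $C$ is an absolute constant. This extends Vinberg's boundedness theorem for
compact hyperbolic Coxeter polytopes to all finitely generated Coxeter groups
and all signatures. The order of the bound is optimal up to the factor $\log^*q$.

For the word-hyperbolic groups of dimension $d$ constructed by Januszkiewicz and
\'Swi\k{a}tkowski, whose signatures were left open by Felikson and Tumarkin,
we prove that $q\ge d/2-O(\sqrt d)$. For those that come from simplices of
groups, a Gram matrix with $q\le d$ exists.
\end{abstract}

\section{Introduction}\label{sec:intro}

Every finitely generated Coxeter group $W$ acts by reflections on a real vector
space with a symmetric bilinear form, given by a Gram matrix $B$ of $W$. The
number $q$ of negative eigenvalues of $B$ is called its {\it negative index}.
The case $q=0$ gives the spherical and Euclidean groups, which Coxeter
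\cite{Cox} enumerated in 1934. The case $q=1$ gives reflection groups in the
hyperbolic spaces $\HH^n$. In general $q$ is arbitrary. We study the relation
between $q$ and the virtual cohomological dimension $\vcd W$.

A cocompact reflection group in $\HH^n$ has $\vcd W=n$. Using Nikulin's
inequality \cite{Nik2} for face numbers of simple polytopes, Vinberg \cite{Vin}
showed that then $n\le29$. For finite covolume, Khovanskii \cite{Kho} and
Prokhorov \cite{Pro} obtained $n\le 995$ in 1986. These numbers have been
lowered considerably in recent preprints of Guo and Zheng \cite{GZ} and of
Kolpakov \cite{Kol}.

Moussong \cite{Mou} conjectured that $\vcd W$ is bounded for all word-hyperbolic
Coxeter groups. In 2003, Januszkiewicz and \'Swi\k{a}tkowski \cite{JS1}
confirmed this for virtual Poincar\'e duality groups. They also disproved it in
general, by constructing right-angled word-hyperbolic groups of arbitrarily
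large dimension. Further examples are in \cite{JS2} and \cite{Osa}. All the
upper bounds mentioned so far come from counting faces of a polytope or of a
homology sphere, and this method is not available for a general Coxeter group.

In 2005, answering a question of Potyagailo that arose from \cite{JS1}, Felikson
and Tumarkin \cite{FT} gave a different series of word-hyperbolic Coxeter
groups, for which they could show that $q$ is large. They left open the problem
of the possible signatures of the groups of \cite{JS1}. Signatures with $q>1$
have since acquired a geometric meaning. Danciger, Gu\'eritaud and Kassel
\cite{DGK} proved that every infinite right-angled word-hyperbolic Coxeter
group acts convex cocompactly on some pseudo-Riemannian hyperbolic space
$\HH^{p,q-1}$. Lee and Marquis \cite{LM} studied examples with $q=2$. For $q=1$,
Douba, Lee, Marquis and Ruffoni \cite{DLMR} showed in 2026 that every finite
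complex of dimension at most $3$ is, after subdivision, the nerve of a convex
cocompact reflection group.

We prove that {\it the negative index controls the cohomological dimension of
every Coxeter group, apart from the contribution of its Euclidean subgroups.}
Let $a(W)$ be the largest rank of the translation lattice of a virtually abelian
standard subgroup of $W$. Let $\log^*q$ be the number of times one must apply
$\log_2$ to $q$ to get a number $\le1$. In Theorem \ref{th:main} we show that
\begin{equation}\label{eq:main}
a(W)\ \le\ \vcd W\ \le\ a(W)+q\,(44\log^*q+C),
\end{equation}
where $C$ is an absolute constant. Neither the number of generators nor the
positive index enters this bound. For a word-hyperbolic group $a(W)\le1$, so
{\it Moussong's conjecture is true for each fixed negative index.}

The same theorem covers discrete embeddings of $W$ in $O(p,q)$ that need not come
from Gram matrices. It is enough that the generators are reflections in positive
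definite subspaces of dimension at most $k$; then $C$ depends on $k$. This
includes complex and quaternionic reflections of order two.

In Sect.~\ref{sub:JS} we turn to the problem of Felikson and Tumarkin. By Theorem
\ref{th:JS}, every Gram matrix of a Januszkiewicz--\'Swi\k{a}tkowski group of
dimension $d$ satisfies
$$
q\ \ge\ d/2-\sqrt{5d/2}-1 .
$$
For the groups obtained from simplices of groups, Proposition \ref{pr:colour}
gives a Gram matrix with $q\le d$. Thus their least negative index is determined
up to a factor $2+o(1)$. These examples also show that the last term of
\eqref{eq:main} cannot be replaced by $o(q)$, even for word-hyperbolic groups.

In Sect.~\ref{sub:edge} we deduce a bound for the Castelnuovo--Mumford regularity
of the edge ideal of a graph in terms of its spectrum.

Our method develops Nikulin's technique of {\it narrow faces} (\cite{Nik1}; see
also \cite[Sect.~4]{Nik3}). There one takes the facet of a hyperbolic polyhedron
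that is farthest from a given point, and finds that the neighbouring facets have
bounded Gram matrix. We replace the point by a negative definite $q$-plane and
repeat the choice many times, while keeping track of the cohomology of the nerve.
The remaining mirrors finally come so close to one point of the symmetric space
that they generate a virtually abelian group. For $q>1$ the position of a mirror
is a vector and not a number. The main work is to choose the mirrors so that an
almost linear number of steps is enough. This is Theorem \ref{th:game}, proved in
Sect.~\ref{sec:game}.

The constant $C$ is large, and for polytopes in $\HH^n$ we do not improve the
known numerical bounds. We have not been able to remove the factor $\log^*q$
from \eqref{eq:main}; see Sect.~\ref{sec:conj}.

\section{Basic facts about Coxeter diagrams, Gram matrices and nerves}
\label{sec:basic}

General references are \cite{Dav} and \cite{Hum}. Let $(W,S)$ be a Coxeter system
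with $S$ finite, and let $m_{st}$ be the order of $st$. Two generators are
{\it neighbours} in the Coxeter diagram if they do not commute. We identify a
subset $T\subset S$ with the subdiagram it spans, and write $W_T$ for the subgroup
it generates.

A subset $T$ is {\it spherical} if $W_T$ is finite. As a graph, a connected
spherical diagram is a path, or a path with one more vertex attached to it by an
edge. We call $T$ {\it elementary} if each of its connected components is
spherical or affine. Proper subsets of a connected affine diagram are spherical.
If $A_1,\dots,A_m$ are the affine components of an elementary set $T$, then $W_T$
is virtually free abelian of rank $\sum_j(|A_j|-1)$. The number $a(W)$ is the
maximum of this sum over all elementary $T$. Clearly $a(W)\le\vcd W$.

A minimal non-elementary subset is called {\it critical}. Critical diagrams are
the diagrams of hyperbolic Coxeter simplices of finite volume and of dimension at
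least $2$. We use the following facts \cite[Sects.~6.8, 6.9]{Hum}. A critical
diagram $F$ is connected and $3\le|F|\le10$. There are finitely many of them with
$|F|\ge4$. Those with $|F|=3$ have labels $m_1,m_2,m_3$ with $\sum1/m_i<1$. The
group $W_F$ is a lattice in the isometry group of $\HH^{|F|-1}$, so it is not
virtually nilpotent.

A {\it Gram matrix} of $(W,S)$ is a real symmetric matrix $B=(B_{st})$ with
$$
B_{st}=-\cos(\pi/m_{st})\ \text{ if }m_{st}<\infty,\qquad
B_{st}\le-1\ \text{ if }m_{st}=\infty .
$$
In particular $B_{ss}=1$. We regard $B$ as a form on the space $\R^S$ with basis
$(e_s)$. The group $W$ acts on this space by $s(x)=x-2B(x,e_s)e_s$.

\begin{definition}\label{def:real}
A realization of $(W,S)$ is a linear action of $W$ on a finite-dimensional real
space $V$, preserving a symmetric bilinear form $B$, such that the
$(-1)$-eigenspace $V_s$ of each $s\in S$ is positive definite. Its negative index
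$q$ is the largest dimension of a negative definite subspace of $V$.

It has type $G$ if it is the action on $\R^S$ defined by a Gram matrix.

It has type $D_k$ if $B$ is non-degenerate, $W$ is embedded as a discrete
subgroup of $O(V,B)$, and $\dim V_s\le k$ for all $s\in S$.
\end{definition}

In any realization, $s$ is the identity on $V_s^\perp$. A generator that commutes
with $s$ preserves $V_s$.

The {\it nerve} $N$ is the simplicial complex of all spherical subsets of $S$.
For a complex $\Sigma$ and a set $U$, we write $\Sigma[U]$ for the subcomplex of
faces contained in $U$. By \cite[Corollary 8.5.5]{Dav},
\begin{equation}\label{eq:davis}
\vcd W=\max\{\,i\ :\ \widetilde H^{i-1}(N[S\setminus T];\Z)\ne0
\text{ for some spherical }T\,\},
\end{equation}
where $T$ may be empty.

The {\it Leray number} $L(\Sigma)$ is the least integer $l\ge0$ such that
$\widetilde H^i(\Sigma[U];\Z)=0$ for all $U$ and all $i\ge l$. Thus
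$\vcd W\le L(N)$. For a vertex $u$ of $\Sigma$, let $\Sigma-u$ be the subcomplex
of faces not containing $u$. Then
\begin{equation}\label{eq:link}
L(\Sigma)\le\max\{L(\Sigma-u),\ L(\lk u)+1\}.
\end{equation}
This well-known inequality (compare \cite{DHS}) follows from the Mayer--Vietoris
sequence
$\widetilde H^{i-1}(\lk u)\to\widetilde H^i(\Sigma)\to\widetilde H^i(\Sigma-u)$,
applied to each $\Sigma[U]$ with $u\in U$.

Finally, let $E$ be a Euclidean space. For $y\in E$ we denote by $y\otimes y$ the
operator $a\mapsto\la y,a\ra y$. For a positive definite symmetric operator $M$ on
$E$ we put
\begin{equation}\label{eq:norm}
\|y\|_M^2=\la M^{-1}y,y\ra=\max_{a\ne0}\frac{\la y,a\ra^2}{\la Ma,a\ra}.
\end{equation}
This norm decreases when $M$ increases. We have
\begin{equation}\label{eq:det}
\det(M+y\otimes y)=(1+\|y\|_M^2)\det M .
\end{equation}
By \eqref{eq:norm} and the Cauchy inequality,
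\begin{equation}\label{eq:coef}
\Big\|\sum_j c_jy_j\Big\|_M^2\le\sum_jc_j^2
\qquad\text{if}\qquad M\ge\sum_jy_j\otimes y_j .
\end{equation}

\section{Narrow sets of mirrors in arbitrary signature}\label{sec:narrow}

We fix a realization $(V,B)$ of negative index $q$.

\subsection{Bases and heights}

A {\it base} is a negative definite subspace $E\subset V$ of dimension $q$. It is
a Euclidean space with the product $\la\,,\ra=-B$ and the norm $|\cdot|$. We have
$V=E\oplus E^\perp$, and $B$ is positive semidefinite on $E^\perp$. The component
$h_E(x)\in E$ of a vector $x\in V$ is called its {\it height}. Thus
\begin{equation}\label{eq:height}
B(x,a)=-\la h_E(x),a\ra\ \text{ for }a\in E,\qquad -B(x,x)\le|h_E(x)|^2 .
\end{equation}
For a form of signature $(n,1)$, a base is a point of $\HH^n$. If $B(x,x)=1$,
then $|h_E(x)|$ is the hyperbolic sine of the distance from this point to the
mirror $x^\perp$.

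The next lemma describes the projection of a base to an intersection of mirrors.

\begin{lemma}\label{lem:proj}
Let $E$ be a base, and let $Z\subset V$ be a positive definite subspace with an
orthonormal basis $z_1,\dots,z_t$. Put
$$
M_Z=I+\sum_i h_E(z_i)\otimes h_E(z_i).
$$
Then the orthogonal projection $E'$ of $E$ to $Z^\perp$ is a base, $h_{E'}$
vanishes on $Z$, and for $x\in Z^\perp$
$$
-B(x,x)\le|h_{E'}(x)|^2=\|h_E(x)\|_{M_Z}^2 .
$$
\end{lemma}

\begin{proof}
The projection of $a\in E$ is $a'=a-\sum_iB(a,z_i)z_i$, and
$$
-B(a',a')=|a|^2+\sum_iB(a,z_i)^2=\la M_Za,a\ra .
$$
Hence $E'$ is negative definite of dimension $q$. It is orthogonal to $Z$. For
$x\in Z^\perp$ we have $B(x,a')=B(x,a)=-\la h_E(x),a\ra$. Therefore
$$
|h_{E'}(x)|^2=\max_{a\ne0}\frac{B(x,a')^2}{-B(a',a')}=\|h_E(x)\|^2_{M_Z}
$$
by \eqref{eq:norm}. The inequality is \eqref{eq:height} for $E'$.
\end{proof}

\subsection{Critical diagrams are not narrow}

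\begin{definition}
A set $F\subset S$ is $\eps$-narrow if there is a base $E$ such that
$|h_E(x)|^2\le\eps B(x,x)$ for all $s\in F$ and all $x\in V_s$.
\end{definition}

\begin{proposition}\label{pr:gap}
There is an absolute constant $\eps>0$ such that no critical set is $\eps$-narrow
in a realization of type $G$. The same holds for type $D_k$, with $\eps$ depending
only on $k$.
\end{proposition}

\begin{proof}
Let $F$ be critical and $\eps$-narrow with the base $E$, and write $h=h_E$.

{\it Type $G$.} There is an absolute constant $\delta>0$ such that some vector
$x=\sum_{s\in F}\xi_se_s$ with $\xi_s\ge0$ and $\sum\xi_s^2=1$ has
$B(x,x)\le-\delta$. Indeed, the form is indefinite on each critical diagram. Since
its off-diagonal entries are $\le0$, a negative vector stays negative when its
coordinates are replaced by their absolute values. For $\xi_s\ge0$, the value
$B(x,x)$ can only decrease when off-diagonal entries decrease. So it suffices to
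consider the finitely many critical diagrams with $|F|\ge4$, whose labels are all
finite, and the triangles $(2,3,7)$, $(2,4,5)$, $(3,3,4)$. This gives $\delta$.
Now by \eqref{eq:height},
$$
\delta\le|h(x)|^2\le\sum_{s\in F}|h(e_s)|^2\le10\eps ,
$$
which is false for $\eps<\delta/10$.

{\it Type $D_k$.} We use the Margulis lemma for the spaces $GL_n(\R)/O(n)$
\cite[\S8]{BGS}, in the following form. For each $n$ there is $\eta_n>0$ such that
a discrete group of linear transformations of a Euclidean space of dimension
$\le n$, generated by elements $g$ with $\|g^{\pm1}\|\le1+\eta_n$, is virtually
nilpotent.

Let $J$ be $-1$ on $E$ and $+1$ on $E^\perp$. Then
$$
\|x\|^2=B(x,Jx)=B(x,x)+2|h(x)|^2
$$
is a Euclidean norm on $V$, with $|B(x,z)|\le\|x\|\,\|z\|$ and $|h(x)|\le\|x\|$.
Assume $\eps\le1/2$. Let $s\in F$ and $\|x\|=1$. Then $s(x)=x-2z$, where $z$ is the
$B$-orthogonal projection of $x$ to $V_s$, and
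$$
B(z,z)=B(z,x)\le\|z\|\le\sqrt{2B(z,z)} .
$$
So $B(z,z)\le2$ and $|h(z)|\le\sqrt{2\eps}\le1$. Since $s$ preserves $B$,
$$
\|s(x)\|^2=1+2\big(|h(x)-2h(z)|^2-|h(x)|^2\big)\le1+16\sqrt{2\eps}.
$$

The space $Y=\sum_{s\in F}(V_s+JV_s)$ has dimension $\le20k$. It is $J$-invariant,
so $B$ is non-degenerate on it and $V=Y\oplus Y^\perp$. The group $W_F$ preserves
$Y$ and acts trivially on $Y^\perp$. Hence it is a discrete subgroup of $GL(Y)$.
If $16\sqrt{2\eps}\le\eta_{20k}$, it is virtually nilpotent, which is a
contradiction.
\end{proof}

\subsection{A selection game}

By Lemma \ref{lem:proj}, passing to an intersection of mirrors replaces the norm
of a height by a smaller norm $\|\cdot\|_M$. We want to make all heights small
with few mirrors. However, after each choice the topological part of the argument
discards some of the remaining mirrors, and we cannot control which ones. This
leads to the following game.

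\begin{definition}
Let $E$ be a Euclidean space of dimension $q\ge1$. A position is a pair $(M,K)$,
where $M$ is a positive definite symmetric operator on $E$ and $K\subset E$ is
compact. Its width is $\max_{y\in K}\|y\|_M^2$, or $0$ if $K$ is empty. In one
move, the first player selects $y\in K$, and $M$ is replaced by $M+y\otimes y$.
Then the second player replaces $K$ by any compact subset of $K$.
\end{definition}

The width never increases during the game.

\begin{theorem}\label{th:game}
For every $\eps>0$ there is a constant $c(\eps)$ such that, from any position, the
first player can force the width to be $\le\eps$ in at most
$q\,(2\log^*q+c(\eps))$ moves.
\end{theorem}

The proof is independent of Coxeter groups, and we postpone it to
Sect.~\ref{sec:game}.

\section{Application to cohomological dimension of Coxeter groups}
\label{sec:appl}

\subsection{Cohomological dimension of arbitrary Coxeter groups}\label{sub:main}

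Our main result is the following.

\begin{theorem}\label{th:main}
Let $(W,S)$ be a Coxeter system with $S$ finite and with nerve $N$. If it has a
Gram matrix with $q$ negative eigenvalues, then
$$
a(W)\ \le\ \vcd W\ \le\ L(N)\ \le\ a(W)+q\,(44\log^*q+C),
$$
where $C$ is an absolute constant. The same inequalities hold, with $C$ depending
only on $k$, if $(W,S)$ has a realization of type $D_k$ and negative index $q$.
\end{theorem}

\begin{proof}
Only the last inequality remains to be proved. For a spherical set $\sigma$ and a
set $U\subset S\setminus\sigma$, consider the complex
$$
N(\sigma,U)=\{\tau\subset U\ :\ \sigma\cup\tau\text{ is spherical}\}.
$$
We call the pair $(\sigma,U)$ {\it essential} if
\begin{equation}\label{eq:ess}
L(N(\sigma,U))\ge L(N)-|\sigma|
\end{equation}
and no proper subset of $U$ satisfies \eqref{eq:ess} with the same $\sigma$. (A
similar minimality condition defines the prime graphs of \cite{BC}.) Since
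$N(\emptyset,S)=N$, there is an essential pair with $\sigma=\emptyset$.

\begin{lemma}\label{lem:ext}
Let $(\sigma,U)$ be essential and $u\in U$. Then there is an essential pair
$(\sigma\cup\{u\},U')$ with $U'\subset U\setminus\{u\}$.
\end{lemma}

\begin{proof}
By minimality, $L(N(\sigma,U\setminus\{u\}))<L(N)-|\sigma|$. In particular $u$ is
a vertex of $N(\sigma,U)$, that is, $\sigma\cup\{u\}$ is spherical. The link of
$u$ is $N(\sigma\cup\{u\},U\setminus\{u\})$. By \eqref{eq:link}, its Leray number
is at least $L(N)-|\sigma|-1$. Take a minimal $U'\subset U\setminus\{u\}$ for which
this inequality still holds.
\end{proof}

We call this operation an {\it extension by $u$}. A generator is {\it active} for
$(\sigma,U)$ if it belongs to a critical subset of $\sigma\cup U$. An extension
does not enlarge $\sigma\cup U$. Hence an inactive generator stays inactive under
all further extensions.

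\begin{lemma}\label{lem:end}
If an essential pair $(\sigma,U)$ has no active generators, then
$L(N)\le a(W)+|\sigma|$.
\end{lemma}

\begin{proof}
The set $\sigma\cup U$ is elementary. Let $A_1,\dots,A_m$ be its affine components.
The sets $A_j\cap U$ are disjoint and non-empty, and the faces of $N(\sigma,U)$ are
the subsets of $U$ that contain none of them. Let $U'\subset U$. If $U'$ is not a
union of some of the sets $A_j\cap U$, then $N(\sigma,U')$ is a cone. Otherwise it
is a join of boundaries of simplices, hence a sphere of dimension at most
$\sum_j(|A_j|-1)-1\le a(W)-1$. So $L(N(\sigma,U))\le a(W)$, and we apply
\eqref{eq:ess}.
\end{proof}

\begin{lemma}\label{lem:isol}
Let $s$ be active for an essential pair. Then at most $22$ extensions lead to an
essential pair for which neither $s$ nor any neighbour of $s$ is active.
\end{lemma}

\begin{proof}
If $s\in U$, we first extend by $s$. Now $s\in\sigma$. Suppose that a critical set
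$F\subset\sigma\cup U$ contains $s$ or a neighbour of $s$. The diagram $F\cup\{s\}$
is connected and has at most $11$ vertices. It meets $U$, since $\sigma$ is
spherical. Take a shortest path in it from $s$ to $U$. Its length is at most $10$,
and all its vertices except the last one, $u$, lie in $\sigma$. We extend by $u$,
and repeat this as long as such a set $F$ exists.

Every generator added in this way lies at distance at most $10$ from $s$ in the
diagram of the current set $\sigma$. This diagram is spherical, so a ball of radius
$10$ in it has at most $21+1$ vertices, including its centre. Thus the process
stops after at most $22$ extensions.
\end{proof}

Take $\eps$ from Proposition \ref{pr:gap}. If $q=0$, all heights vanish. Then
there are no critical sets, and Lemma \ref{lem:end} applies with
$\sigma=\emptyset$. So let $q\ge1$. Fix a base $E$ and write $h=h_E$.

We construct a sequence of essential pairs, together with generators
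$s_1,s_2,\dots$ and vectors $x_1,x_2,\dots$. We start from an essential pair with
$\sigma=\emptyset$. After $t$ rounds the following will hold:
\begin{enumerate}
\item[(i)] $|\sigma|\le22t$, and every active generator commutes with
$s_1,\dots,s_t$;
\item[(ii)] the space $Z_t=V_{s_1}+\dots+V_{s_t}$ is positive definite, and
$x_1,\dots,x_t$ are orthonormal vectors in it.
\end{enumerate}
By (i) and (ii), an active generator $u$ preserves both summands of
$V=Z_t\oplus Z_t^\perp$. Therefore
\begin{equation}\label{eq:split}
V_u=(V_u\cap Z_t)\oplus(V_u\cap Z_t^\perp).
\end{equation}
To these data we attach the position
\begin{align*}
M_t&=I+\sum_{i\le t}h(x_i)\otimes h(x_i),\\
K_t&=\{h(x)\ :\ x\in V_u\cap Z_t^\perp,\ B(x,x)=1,\ u\text{ is active}\}.
\end{align*}

Suppose that its width is greater than $\eps$. The strategy of Theorem
\ref{th:game} selects a point $h(x_{t+1})\in K_t$, where $x_{t+1}$ is a unit vector
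of $V_{s_{t+1}}\cap Z_t^\perp$ and $s_{t+1}$ is active. We apply Lemma
\ref{lem:isol} to $s_{t+1}$. This gives (i) for $t+1$. Property (ii) follows from
\eqref{eq:split} with $u=s_{t+1}$. The set of active generators has decreased and
$Z_t$ has increased, so $K_{t+1}$ is a compact subset of $K_t$. Thus each round is
a move of the game. By Theorem \ref{th:game}, the width is at most $\eps$ for some
$$
t\le q\,(2\log^*q+c(\eps)).
$$

We claim that no active generators are left at this moment. Let $E'$ be the
projection of $E$ to $Z_t^\perp$. Completing $x_1,\dots,x_t$ to an orthonormal
basis of $Z_t$, we see that $M_{Z_t}\ge M_t$. Let $u$ be active and $x\in V_u$.
Write $x=x'+x''$ according to \eqref{eq:split}. By Lemma \ref{lem:proj},
$$
|h_{E'}(x)|^2=\|h(x'')\|^2_{M_{Z_t}}\le\|h(x'')\|^2_{M_t}
\le\eps B(x'',x'')\le\eps B(x,x).
$$
So every critical subset of $\sigma\cup U$ is $\eps$-narrow. By Proposition
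\ref{pr:gap} there are no such subsets, which proves the claim.

Now Lemma \ref{lem:end} gives $L(N)\le a(W)+22t$. The theorem follows with
$C=22\,c(\eps)$.
\end{proof}

A word-hyperbolic group does not contain $\Z^2$, so it has $a(W)\le1$. We may
assume $C\ge1$. Considering separately $q\le d$ and $q>d$, we obtain

\begin{corollary}\label{cor:hyp}
Let $W$ be a word-hyperbolic Coxeter group with $\vcd W=d$. Then every realization
of type $G$ or $D_k$ has negative index
$$
q\ \ge\ \frac{d-1}{44\log^*d+C},
$$
with $C$ as in Theorem \ref{th:main}.
\end{corollary}

Under the inclusions $U(p,q)\subset O(2p,2q)$ and $Sp(p,q)\subset O(4p,4q)$, a
reflection of order two in a positive vector has a positive definite
$(-1)$-eigenspace of dimension $2$ or $4$. So the corollary applies to these groups
too. For example, consider word-hyperbolic Coxeter groups embedded discretely in
$O(n,1)$, $O(n,2)$, $U(n,1)$ or $Sp(n,1)$, with the generators acting by such
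reflections. Their dimension is bounded by a constant that does not depend on $n$.

\subsection{Signatures of the groups of Januszkiewicz and \'Swi\k{a}tkowski}
\label{sub:JS}

Here $W$ is right-angled, that is, $m_{st}\in\{2,\infty\}$ for $s\ne t$. The nerves
of such groups are exactly the finite flag complexes. By \cite{Mou}, $W$ is
word-hyperbolic if and only if its nerve has no induced cycle of length $4$.

The nerves of the groups in \cite{JS1} are pseudomanifolds: they have dimension
$d-1$, and each face of dimension $d-2$ lies in exactly two faces of dimension
$d-1$. The sum of all top faces is then a cycle modulo $2$, so $\vcd W=d$ by
\eqref{eq:davis}. Thus the next theorem applies to these groups. In this situation
no game is needed. We can take the farthest vertex at once, and use the exchange
argument for determinants that is familiar from optimal design \cite{Fed}.

\begin{theorem}\label{th:JS}
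Let $W$ be a right-angled word-hyperbolic Coxeter group with $\vcd W=d\ge2$, whose
nerve has dimension $d-1$. If a Gram matrix of $W$ has $q$ negative eigenvalues,
then
$$
d\le2q+2\sqrt{5q}+2 .
$$
In particular, $q\ge d/2-\sqrt{5d/2}-1$.
\end{theorem}

\begin{proof}
By \eqref{eq:davis}, some subcomplex of $N$ has non-zero integral cohomology in the
top degree $d-1$. So $N$ carries a non-zero $(d-1)$-cycle modulo some prime. Let
$\mathcal C$ be the set of faces in its support.

Fix a base $E$ and put $h_s=h_E(e_s)$. For $\sigma\in\mathcal C$ the vectors $e_v$,
$v\in\sigma$, are orthonormal. Choose $\sigma\in\mathcal C$ for which the operator
$$
M=I+\sum_{v\in\sigma}h_v\otimes h_v
$$
has the largest determinant. Put $\tau_v=\|h_v\|_M^2$ and
$T=\sum_{v\in\sigma}\tau_v$. Since $M_v=M-h_v\otimes h_v$ is positive definite and
$\det M_v=(1-\tau_v)\det M$, we have
$$
0\le\tau_v<1,\qquad \|h_v\|^2_{M_v}=\frac{\tau_v}{1-\tau_v},\qquad
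T=q-\tr M^{-1}\le q .
$$

As $\mathcal C$ supports a cycle, for each $v\in\sigma$ there is a generator
$w(v)\notin\sigma$ with $(\sigma\setminus\{v\})\cup\{w(v)\}\in\mathcal C$. It does
not commute with $v$, because $\dim N=d-1$. So
$$
c_v=-B(e_v,e_{w(v)})\ge1,
$$
and the generators $w(v)$ are distinct. They pairwise do not commute. Otherwise
$v,w(v),v',w(v')$ would generate a product of two infinite dihedral groups.

By the choice of $\sigma$ and by \eqref{eq:det},
\begin{equation}\label{eq:exch}
\|h_{w(v)}\|_M^2\le\|h_{w(v)}\|_{M_v}^2\le\|h_v\|_{M_v}^2=\frac{\tau_v}{1-\tau_v}.
\end{equation}
Apply Lemma \ref{lem:proj} to the span of the $e_{v'}$,
$v'\in\sigma\setminus\{v\}$, and to the vector $e_v+e_{w(v)}$. With
\eqref{eq:exch} it gives $2c_v-2\le4\tau_v/(1-\tau_v)$, that is,
\begin{equation}\label{eq:cv}
(1-\tau_v)\,c_v\le1+\tau_v .
\end{equation}

The vectors $f_v=e_{w(v)}+c_ve_v$ are orthogonal to all $e_{v'}$, $v'\in\sigma$.
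They satisfy $B(f_v,f_v)=1-c_v^2$, and $B(f_v,f_{v'})\le-1$ for $v\ne v'$. Put
$$
\alpha_v=1-\tau_v,\quad x=\sum_v\alpha_vf_v,\quad A=\sum_v\alpha_v=d-T,\quad
Q=\Big(\sum_v\alpha_v^2c_v^2\Big)^{1/2}.
$$
Then $A>0$, and $Q^2\le\sum_v(1+\tau_v)^2\le d+3T$ by \eqref{eq:cv}. On the one
hand,
$$
-B(x,x)\ \ge\ Q^2+A^2-2\sum_v\alpha_v^2\ \ge\ Q^2+A^2-2A .
$$
On the other hand, by \eqref{eq:coef}, \eqref{eq:exch} and the Cauchy inequality,
\begin{align*}
\|h_E(x)\|_M&\le\sum_v\alpha_v\|h_{w(v)}\|_M+\Big\|\sum_v\alpha_vc_vh_v\Big\|_M\\
&\le\sum_v\sqrt{\tau_v\alpha_v}+Q\ \le\ \sqrt{TA}+Q .
\end{align*}
Lemma \ref{lem:proj} gives $-B(x,x)\le\|h_E(x)\|_M^2$. Hence
$A^2-2A\le TA+2Q\sqrt{TA}$. Dividing by $A$, we get
$$
d-2T-2\ \le\ 2\sqrt{\frac{T(d+3T)}{d-T}} .
$$
If $d\ge2T$, then $d+3T\le5(d-T)$, and so $d\le2T+2\sqrt{5T}+2$. If $d<2T$, this
inequality is trivial. Since $T\le q$, the first statement follows. The second
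follows from the first when $q\le d/2$, and is trivial otherwise.
\end{proof}

Now we bound the least negative index from above.

\begin{proposition}\label{pr:colour}
Let $W$ be right-angled. Suppose that the vertices of its nerve can be coloured
with $d$ colours so that adjacent vertices have different colours. Then $W$ has a
Gram matrix with at most $d$ negative eigenvalues.
\end{proposition}

\begin{proof}
Distinct generators of the same colour do not commute. Take any Gram matrix $B$,
and subtract $t>0$ from the entries of all such pairs. The result $B_t$ is again a
Gram matrix. Consider the vectors $x=\sum\xi_se_s$ whose coordinates have sum zero
in each colour. They form a subspace of codimension at most $d$, on which
$$
B_t(x,x)=B(x,x)+t\sum_s\xi_s^2 .
$$
For large $t$ this subspace is positive definite.
\end{proof}

By \cite[Sect.~19]{JS2}, for each $d\ge2$ there is a simplex of finite groups over
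a simplex $\Delta$ of dimension $d-1$, with the groups $\Z/2$ on the faces of
codimension one, which has a finite development $N$ that is flag and has no induced
$4$-cycles. Such an $N$ is a pseudomanifold of dimension $d-1$. Its projection to
$\Delta$ colours its vertices with $d$ colours. We conclude:

\begin{corollary}\label{cor:JS}
The right-angled Coxeter group with such a nerve $N$ is word-hyperbolic and has
virtual cohomological dimension $d$. The least negative index $q_{\min}$ of its
Gram matrices satisfies
$$
d/2-\sqrt{5d/2}-1\ \le\ q_{\min}\ \le\ d .
$$
\end{corollary}

These groups have $\vcd W-a(W)\ge q_{\min}-1$. So the order of the bounds in
Theorem \ref{th:main} and Corollary \ref{cor:hyp} is optimal up to the iterated
logarithm.

\subsection{Regularity of edge ideals}\label{sub:edge}

Let $\Gamma$ be a finite simple graph with vertex set $S$. Its edge ideal
$I(\Gamma)$ is generated by the products $x_sx_t$, over all edges $st$, in the
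polynomial ring $R$ on the variables $x_s$ over a field. Let $\nu(\Gamma)$ be the
largest number of edges in an induced matching of $\Gamma$. Katzman \cite{Kat}
proved that $\reg R/I(\Gamma)\ge\nu(\Gamma)$. Upper bounds in terms of matchings
and coverings are discussed in \cite{Woo}. Theorem \ref{th:main} gives a spectral
upper bound.

\begin{corollary}
If the adjacency matrix of $\Gamma$ has $q$ eigenvalues greater than $1$, counted
with multiplicity, then over any field
$$
\reg R/I(\Gamma)\ \le\ \nu(\Gamma)+q\,(44\log^*q+C).
$$
\end{corollary}

\begin{proof}
Let $W$ be the right-angled group with $m_{st}=\infty$ exactly for the edges of
$\Gamma$. The identity matrix minus the adjacency matrix is a Gram matrix of $W$
with $q$ negative eigenvalues. The components of an elementary set are single
vertices and single edges, so $a(W)=\nu(\Gamma)$. The ring $R/I(\Gamma)$ is the
Stanley--Reisner ring of the nerve $N$. By Hochster's formula \cite{Hoc}, its
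regularity is the largest $i$ such that some $N[U]$ has non-zero reduced cohomology
in degree $i-1$ over the field. By the universal coefficient theorem this number is
at most $L(N)$.
\end{proof}

\section{A strategy for the selection game}\label{sec:game}

Here we prove Theorem \ref{th:game}. We play for the first player, in three stages.
The first stage is the classical orthogonalization with pivoting \cite{BG}. The
last one is the comparison of a determinant with a trace known as the elliptical
potential argument (see \cite{APS}). The middle stage applies this comparison to
the product of $M$ with a second operator, which may change without the cost of a
move.

\subsection{From an arbitrary width to the width $4^q$}

\begin{lemma}\label{lem:first}
From any position, we can force the width to be $\le4^q$ in at most $q$ moves.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_{i-1}$ have been selected. If $K$ lies in their linear
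span, we stop. Otherwise we select a point $y_i\in K$ farthest from this span. Let
$n_i$ be the component of $y_i$ orthogonal to the span, and put
$f_i(y)=\la y,n_i\ra/|n_i|^2$. Then $f_i(y_i)=1$, and $f_i(y_j)=0$ for $j<i$. Also
$|f_i|\le1$ on the current set $K$, and hence on all later ones.

We stop after $t\le q$ moves. Any $y$ in the final set $K$ can be written as
$y=\sum_{j\le t}c_jy_j$. Applying $f_i$, we get $|c_i|\le1+\sum_{j>i}|c_j|$. Hence
$|c_i|\le2^{t-i}$, and $\|y\|_M^2\le\sum c_i^2\le4^q$ by \eqref{eq:coef}.
\end{proof}

\subsection{From the width $\Lambda$ to the width $16(\log_2\Lambda)^2$}

\begin{lemma}\label{lem:second}
From a position of width $\le\Lambda$, where $\Lambda\ge2$, we can force the width
to be $\le16(\log_2\Lambda)^2$ in fewer than $2q$ moves.
\end{lemma}

\begin{proof}
Put $b=2\log_2\Lambda\ge2$ and $\theta=1/(4b)$. We keep an auxiliary positive
definite operator $P$. Initially $P=\Lambda^{-1}M^{-1}$, so that $\la Py,y\ra\le1$
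on $K$. The eigenvalues of $MP$ are those of $P^{1/2}MP^{1/2}$. They are positive,
and initially they all equal $1/\Lambda$.

As long as the least eigenvalue of $MP$ is smaller than $\theta$, we form the
operator
$$
R=(P^{-1}+\theta^{-1}M)^{-1}
$$
and perform one of the following steps.
\begin{enumerate}
\item[(a)] If some $y\in K$ has $\la Ry,y\ra\ge1$, we make a move and select this
$y$. The operator $P$ is unchanged.
\item[(b)] Otherwise we replace $P$ by $P+R$, and make no move.
\end{enumerate}

First we count the steps (b). Since $MR=MP(I+\theta^{-1}MP)^{-1}$, such a step
replaces each eigenvalue $\lambda$ of $MP$ by
$$
\lambda+\frac{\lambda\theta}{\lambda+\theta}.
$$
This is an increasing function of $\lambda$. It lies between $\lambda$ and
$\lambda+\theta$, and it is at least $3\lambda/2$ for $\lambda\le\theta$. A step (a)
does not decrease the least eigenvalue. So the $j$-th step (b) can occur only if
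$(3/2)^{j-1}/\Lambda<\theta$. Since $\theta\le1/8$, this implies
$j+1<\log_{3/2}\Lambda\le b$. Each step (b) increases $\la Py,y\ra$ by less than $1$
for $y\in K$. Hence at all times
\begin{equation}\label{eq:budget}
\la Py,y\ra\le b\qquad\text{for all }y\in K .
\end{equation}

Now we count the steps (a). Initially $\tr(MP)=q/\Lambda\le q/2$. All steps (b)
together add at most $b\theta q=q/4$ to this trace. A step (a) adds
$\la Py,y\ra\le b$. So after $t$ moves
$$
\tr(MP)\le q+tb .
$$
Consider
$$
D=\det(I+\theta^{-1}MP)=\det(P^{-1}+\theta^{-1}M)\det P .
$$
Initially $D\ge1$, and a step (b) does not decrease $D$. By \eqref{eq:det}, a step
(a) multiplies $D$ by $1+\theta^{-1}\la Ry,y\ra>4b$. After $t$ moves, the inequality
between the geometric and arithmetic means gives
$$
(4b)^t\ \le\ D\ \le\ \big(1+4b\,(1+tb/q)\big)^q .
$$
For $t=2q$ this would mean $16b^2\le1+4b+8b^2$, which is false for $b\ge2$.

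Thus the process stops after fewer than $2q$ moves. At that moment all eigenvalues
of $MP$ are at least $\theta$, that is, $M^{-1}\le\theta^{-1}P$. By
\eqref{eq:budget}, the width is at most $b/\theta=4b^2=16(\log_2\Lambda)^2$.
\end{proof}

\subsection{From a bounded width to the width $\eps$}

By Lemma \ref{lem:first}, after at most $q$ moves the width is at most $2^{8r}$ with
$r=q$. Whenever the width is at most $2^{8r}$ with $r\ge4$, Lemma \ref{lem:second}
reduces it to at most
$$
2^{10}r^2\le r^8=2^{8\log_2r}.
$$
So fewer than $2q$ moves replace $r$ by $\log_2r$. After at most $\log^*q$
repetitions we have $r<4$, and the width is at most $2^{32}$. Let $M_0$ be the
operator at this moment.

From now on, while the width exceeds $\eps$, we select any $y\in K$ with
$\|y\|_M^2>\eps$. After $t$ such moves $\tr(M_0^{-1}M)\le q+2^{32}t$. By
\eqref{eq:det} and the inequality between the means,
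$$
(1+\eps)^t\le\frac{\det M}{\det M_0}\le\Big(1+2^{32}\,\frac tq\Big)^q .
$$
So $\xi=t/q$ satisfies $(1+\eps)^\xi\le1+2^{32}\xi$. This bounds $\xi$ by a constant
$c'(\eps)$. The total number of moves is at most $q+2q\log^*q+c'(\eps)q$, and
Theorem \ref{th:game} holds with $c(\eps)=1+c'(\eps)$. \qed

\section{A conjecture about a linear bound}\label{sec:conj}

Theorem \ref{th:JS} and Corollary \ref{cor:JS} suggest the following.

\begin{conjecture}
There is an absolute constant $C$ such that $\vcd W\le a(W)+Cq$ for every finitely
generated Coxeter group $W$ that has a Gram matrix with $q$ negative eigenvalues.
\end{conjecture}

The iterated logarithm enters our proof only through the repetition of Lemma
\ref{lem:second}, and this repetition is needed only because of the second player.
Indeed, suppose that $K$ never changes. Select $t>q$ points of $K$, with
repetitions allowed, so as to maximize $\det M$. One of them has
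$\|y\|_M^2\le q/t$. Exchanging it as in \eqref{eq:exch} shows that the width is at
most $q/(t-q)$. We do not know whether a linear number of moves is enough in the
full game. We also do not know whether the coefficient $2$ of $q$ in Theorem
\ref{th:JS} can be lowered. By Corollary \ref{cor:JS}, it cannot be less than $1$.

\end{document}
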